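\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mN}{{\mathcal N}}
\newcommand{\mP}{{\mathcal P}}
\newcommand{\mR}{{\mathcal R}}
\newcommand{\mS}{{\mathcal S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pv}{p.v.}

\begin{document}

\title[The sharp range for Neumann's series]
{The sharp range for Neumann's series on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Neumann's series for the double layer potential, with smooth data, converges in $L_q$ on every Lipschitz domain in $\R^n$, $n\ge3$, when $q<(4+2\sqrt2)\frac{n-1}{n-2}$. For each larger $q$ it diverges exponentially, with polynomial data, on a bi-Lipschitz image of the ball. Divergence also occurs on strongly Lipschitz domains in each dimension $n\ge 3$, and for these the range valid in all dimensions is exactly $q\le 4+2\sqrt2$.
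For Maxwell's equations in isotropic media with loss angle at most $\phi$, we find the sharp exponent $\cos(\phi/2)$ for the decay of energy in small balls. For every $\phi>0$ we construct a strongly Lipschitz dielectric which scatters plane waves into fields that are not Cauchy integrals of $L_2$ densities. This disproves a conjecture of Ros\'en.
\end{abstract}

\keywords{Double layer potential, Neumann series, Maxwell scattering, laminates}
\subjclass[2020]{31B10, 45E05, 35B27, 35Q61}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain with connected complement, boundary $\Sigma$ and outward unit normal $\nu$, and let $\Phi$ be the fundamental solution of $\Delta$. The double layer potential operator is
$$
  Kf(x)=2\pv\int_\Sigma(\nabla\Phi)(y-x)\cdot\nu(y)f(y)\,d\sigma(y),\qquad x\in\Sigma,
$$
normalized so that $K1=1$. The Dirichlet problem with datum $g$ leads to the equation $f+Kf=2g$. Carl Neumann's method for solving it is to show that $K^mg$ tends to a constant $c$, and to sum the series
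\begin{equation}\label{eq:neumann}
  f=c+2\sum_{m=0}^\infty(-1)^m(K^mg-c).
\end{equation}
As in Ros\'en~\cite{Ro}, we distinguish between \emph{Lipschitz} domains, whose boundaries are locally flattened by bi-Lipschitz maps, and \emph{strongly Lipschitz} domains, whose boundaries are locally Lipschitz graphs.

By an energy argument which goes back to Poincar\'e, \eqref{eq:neumann} converges in $H^{1/2}(\Sigma)$. Kenig's spectral radius conjecture \cite{Ke} predicted geometric convergence in $L_2(\Sigma)$ for all $g\in L_2(\Sigma)$, and was recently disproved by Colbrook and Sadeghi~\cite{CS}. Data for which the series diverges in $L_2$ are necessarily rough. The classical question therefore remains. Does Neumann's method converge for smooth data, uniformly or at least in every $L_q$?

In this paper we show that it does not, and we find the exponent at which it breaks down. It is
$$
  q_n=(4+2\sqrt2)\,\frac{n-1}{n-2},
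$$
so that $q_3=8+4\sqrt2$. Our results, proved in Theorems~\ref{thm:main} and \ref{thm:graph}, are the following.
\begin{itemize}
\item If $q<q_n$, then \eqref{eq:neumann} converges geometrically in $L_q(\Sigma)$, for every Lipschitz domain and every Lipschitz function $g$.
\item If $q>q_n$, then there is a Lipschitz domain, smooth except at one point, and a monomial $g$, for which the terms in \eqref{eq:neumann} grow exponentially in $L_q(\Sigma)$.
\item For each $n\ge3$, the same happens on a strongly Lipschitz domain for some $q<\infty$. Convergence holds on all strongly Lipschitz domains in all dimensions if and only if $q\le 4+2\sqrt2$.
\end{itemize}
The cause of divergence is an eigenvalue of $K^*$ outside the unit disc. The eigenvalues of $K^*$ in $L_2(\Sigma)$ are known to lie in $[-1,1]$. We show in Theorem~\ref{thm:lens} that in $L_p(\Sigma)$, for $p$ near $1$, they lie in a lens with vertices $\pm1$, and we determine the angle of this lens. It equals the unit disc when $p$ is the exponent dual to $q_n$.

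Our motivation comes from Maxwell's equations. Ros\'en~\cite[Algorithm 5.1]{Ro} proposed a spin integral equation for scattering in piecewise constant conducting media, in which the fields are Cauchy integrals of $L_2$ densities. He conjectured that the underlying problem is well posed for Lipschitz interfaces, and related this to the spectral radius conjecture. The counterexample \cite{CS} closes that route, but does not say how singular the scattered field of a plane wave can be. If the complex permittivity has argument in $[0,\phi]$, we prove the edge condition
\begin{equation}\label{eq:edge}
  \int_{|x-x_0|<r}|E|^2dx=O(r^\gamma),\qquad r\to0,
\end{equation}
for all $\gamma<\cos(\phi/2)$. We show in Theorem~\ref{thm:maxwell} that this exponent is optimal, already for plane waves incident on one homogeneous Lipschitz body. Cauchy integrals of $L_2$ densities satisfy \eqref{eq:edge} for all $\gamma<1$. For every $\phi>0$, we violate this with a strongly Lipschitz body.

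To explain the ideas, we recall that $\lambda-K$ encodes the equation $\dv(a\nabla u)=0$, where $a=1$ outside $\Omega$ and $a=\kappa=(\lambda+1)/(\lambda-1)$ in $\Omega$. The condition $|\lambda|>1$ means that $|\arg\kappa|<\pi/2$. We need finite energy solutions $u$ which are unbounded, and we think of the two materials as resistors and capacitors. A passive network of such elements can amplify voltage, provided the impedance increases from each stage to the next. In $\R^n$, $n\ge3$, impedance increases as the length scale shrinks, so stages can be cascaded towards a point. The optimal arrangement has resistors and capacitors along two families of spirals which wind in opposite directions. See Example~\ref{ex:spiral}. We build this medium by lamination, and then deform a half space until it nearly fills one of the two materials.

The case of a graph in $\R^3$ needs a different idea, since the horizontal sections of $\Omega$ are then nested planar sets. Moving upwards, we can only open switches in a planar network. For real $\kappa$ this decreases the effective conductance monotonically. For complex $\kappa$ we can make the conductance trace a von Koch curve of arbitrarily large length, and in Section~\ref{sec:graph} we convert this length into blow-up at a point.

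Two questions are left open. At $q=q_n$ we show that all eigenvalues lie in the unit disc and that $K^mg$ grows subexponentially, but not that it converges. For strongly Lipschitz domains in a fixed dimension, we only locate the critical exponent between $q_n$ and $(4+2\sqrt2)\frac{n-1}{n-3}$ when $n\ge4$, and in $[q_3,\infty)$ when $n=3$.

We end this introduction with a comparison to earlier work. For Neumann's method in the uniform norm on boundaries of finite cyclic variation and on polyhedra, see Kr\'al~\cite{Kr} and Rathsfeld~\cite{Ra}. For the energy theory, see Steinbach and Wendland~\cite{SW} and Khavinson, Putinar and Shapiro~\cite{KPS}. The $L_2$ conjecture holds on convex domains by Fabes, Sand and Seo~\cite{FSS} and on strongly Lipschitz polyhedra in $\R^3$ by Elschner~\cite{El}. Non-real spectrum generated by conical points was computed by Helsing and Perfekt~\cite{HP}. Our graphs belong to the locally dilation invariant class which Chandler-Wilde, Hagger, Perfekt and Virtanen~\cite{CHPV} studied by Floquet theory.

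Our positive results rest on a known estimate, coming from the $L_p$ dissipativity of Cialdea and Maz'ya~\cite{CM}, or $p$-ellipticity \cite{CD,DP,Eg}. Irregular solutions for complex matrix coefficients were found by Maz'ya, Nazarov and Plamenevski\u\i~\cite{MNP} and by Frehse~\cite{Fr}, and Example~\ref{ex:spiral} is in their spirit. Voltage gain in passive networks goes back at least to Epstein~\cite{Ep}. For laminates we follow Tartar~\cite{Ta} and Milton~\cite{Mi1}, and Proposition~\ref{prop:lam} is a relative of the realizability results in \cite{Mi2}. Growth under repeated refinement, which we use in Proposition~\ref{prop:koch}, is also the mechanism in the computer assisted construction \cite{CS}, although the refinement there is a different one.

\section{Layer potentials and transmission problems}\label{sec:notation}

In this section we fix notation and recall how $K$ is related to transmission problems. Functions are complex valued, and both the dot product and the pairing $\langle\psi,f\rangle=\int_\Sigma\psi f\,d\sigma$ are bilinear. The exponents $1<p,q<\infty$ are always dual. Both $\Omega$ and $\Omega^-=\R^n\setminus\overline\Omega$ are assumed connected. We fix an angle $0<\phi<\pi$ and write
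$$
  \theta=\phi/2,\qquad q_n(\phi)=\frac{n-1}{(n-2)\sin^2(\phi/4)}.
$$
Thus $q_n=q_n(\pi/2)$.

Let $\dot H^1$ be the completion of $C_c^\infty(\R^n)$ in the norm $\|\nabla w\|_2$. We use the Sobolev extension theorem for $\Omega$ and $\Omega^-$, and the trace theorem $\dot H^1\to L_{2(n-1)/(n-2)}(\Sigma)$. The operator $K$ is bounded on $L_q(\Sigma)$. This is due to Coifman, McIntosh and Meyer~\cite{CMcM} for graphs. For uniformly rectifiable boundaries, which include ours, see \cite[Sec.~3]{HMT}.

For $f\in C_c^\infty(\R^n)$, Green's formula gives $\int_\Omega(\nabla\Phi)(y-x)\cdot\nabla f(y)dy=\frac12(Kf-f)(x)$ at almost every $x\in\Sigma$. By Fubini's theorem, the single layer potential $\mS\psi=\Phi*(\psi\,d\sigma)$ of $\psi\in L_p(\Sigma)$ therefore satisfies
\begin{equation}\label{eq:green}
  \int_{\R^n}\nabla\mS\psi\cdot\nabla f=-\langle\psi,f\rangle,\qquad
  \int_\Omega\nabla\mS\psi\cdot\nabla f=\tfrac12\langle\psi,Kf-f\rangle.
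\end{equation}
If $\psi\in L_2(\Sigma)$, then $\mS\psi\in\dot H^1$ and \eqref{eq:green} extends to $f\in\dot H^1$.

To $\lambda\in\C\setminus[-1,1]$ we associate
$$
  \kappa=\frac{\lambda+1}{\lambda-1}\qquad\text{and}\qquad a=1+(\kappa-1)1_\Omega.
$$
Then $|\arg\kappa|<\pi$, and $|\lambda|>1$ if and only if $\re\kappa>0$. From \eqref{eq:green} we obtain
\begin{equation}\label{eq:trans}
  \int_{\R^n}a\nabla\mS\psi\cdot\nabla f=\tfrac{\kappa-1}2\langle K^*\psi-\lambda\psi,f\rangle.
\end{equation}

Define a self-adjoint operator $0\le\mP\le I$ on $\dot H^1$ by $\int_{\R^n}\nabla\mP w\cdot\nabla f=\int_\Omega\nabla w\cdot\nabla f$. Choosing $f=\mS\psi$ and using \eqref{eq:green}, we see that
\begin{equation}\label{eq:intertwine}
  K(w|_\Sigma)=(w-2\mP w)|_\Sigma,\qquad w\in\dot H^1.
\end{equation}
For $g\in\dot H^1$, the function $u_\lambda=(\lambda-I+2\mP)^{-1}g\in\dot H^1$ depends holomorphically on $\lambda\notin[-1,1]$, and
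\begin{equation}\label{eq:resolvent}
  (\lambda-K)(u_\lambda|_\Sigma)=g|_\Sigma,\qquad \dv(a\nabla u_\lambda)=\tfrac{\kappa-1}2\Delta g.
\end{equation}

\section{Known estimates}\label{sec:known}

The two propositions in this section are known. See \cite{SW,KPS} for the first, and \cite{CM,DP,Eg} for estimates of the second kind. We give short proofs of the versions that we need.

\begin{prop}\label{prop:poincare}
There is $\rho<1$ such that for every $g\in\dot H^1$ we have $\|K^mg-c\|_{L_2(\Sigma)}=O(\rho^m)$ for some constant $c$.
\end{prop}

\begin{proof}
If $w$ has zero trace, then $\mP w=1_\Omega w$. Hence $\mP$ preserves the orthogonal complement $\mH$ of such functions, which consists of the energy minimizers for given traces. Let $e\in\mH$ have trace $1$, so that $\mP e=0$. Suppose that $w\in\mH$ is orthogonal to $e$, and let $c$ be its mean over $\Omega$. Sobolev extension and Poincar\'e's inequality give
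$$
  \|\nabla w\|_2\le\|\nabla(w-ce)\|_2\lesssim\|w-c\|_{H^1(\Omega)}\lesssim\|\nabla w\|_{L_2(\Omega)}.
$$
Extension from $\Omega^-$ gives $\|\nabla w\|_2\lesssim\|\nabla w\|_{L_2(\Omega^-)}$. Thus $\|I-2\mP\|<1$ on $\mH\ominus\C e$, and we apply \eqref{eq:intertwine}.
\end{proof}

\begin{prop}\label{prop:moser}
Let $U\subset\R^n$ be a ball, and let $a$ be a measurable function with $|a|\approx1$ and $0\le\arg a\le\phi$. Suppose that $u\in H^1(U)$ solves $\dv(a\nabla u)=\dv F$, where $F\in L_n(U)$. If $2\le s<\sin^{-2}(\phi/4)$, then $|u|^{s/2}\in H^1_{\rm loc}(U)$. The local bounds depend only on $s$, $\phi$, the bounds on $|a|$, and bounds on $\|u\|_2$ and $\|F\|_n$.
\end{prop}

\begin{proof}
Let $G=\min(|u|,N)^{s-2}$ and $Q=\nabla u\cdot\nabla(G\bar u)$. Where $|u|\ge N$ we have $Q=G|\nabla u|^2$. Where $0<|u|<N$, we write $\bar u\nabla u/|u|=X+iY$ with $X,Y$ real and find
$$
  Q=G\big((s-1)|X|^2+|Y|^2+i(s-2)X\cdot Y\big).
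$$
Thus $|Q|\ge G|\nabla u|^2$ and $|\arg Q|\le\arcsin(1-2/s)$. The hypothesis on $s$ says that $1-2/s<\cos\theta$, and so $\re(e^{-i\theta}aQ)\gtrsim G|\nabla u|^2$.

Let $w=G^{1/2}|u|$, so that $|\nabla w|^2\lesssim G|\nabla u|^2$. Testing the equation with $\eta^2G\bar u$, where $\eta$ is a real cutoff, gives
$$
  \|\nabla(\eta w)\|_2^2\lesssim\int|\nabla\eta|^2w^2+\int\eta^2G|F|^2.
$$
Since $G\le w^{2-4/s}\le\varepsilon w^2+C_\varepsilon$, the last term is at most
$\varepsilon\|F\|_n^2\|\eta w\|_{2n/(n-2)}^2+C_\varepsilon\|\eta F\|_2^2$,
and the first part of this is absorbed by Sobolev's inequality. Letting $N\to\infty$, we see that $u\in L_{s,\rm loc}$ implies $|u|^{s/2}\in H^1_{\rm loc}$, and hence $u\in L_{sn/(n-2),\rm loc}$. Starting from the exponent $2$, we reach $s$ in finitely many steps.
\end{proof}

\begin{cor}\label{cor:resolvent}
Let $g$ be a compactly supported Lipschitz function and let $q<q_n(\phi)$. Then $u_\lambda|_\Sigma$ is bounded in $L_q(\Sigma)$, as $\lambda$ ranges over any compact subset of $\C\setminus[-1,1]$ on which $|\arg\kappa|\le\phi$.
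\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:moser} to \eqref{eq:resolvent}, or to its complex conjugate, and then apply the trace theorem to $|u_\lambda|^{s/2}$.
\end{proof}

\section{Spiral laminates and new eigenvalues}\label{sec:spiral}

In this section we prove that Corollary~\ref{cor:resolvent} is sharp. We first work with matrix coefficients, for which solutions can be written down.

By a \emph{medium} we mean a bounded measurable field $A$ of complex symmetric matrices on $\R^n\setminus\{0\}$, with uniformly positive definite real part, such that $A(2x)=A(x)$. Let $\mH_z$ be the space of $v\in H^1_{\rm loc}(\R^n\setminus\{0\})$ with $v(2x)=2^zv(x)$, normed by $H^1(\mR)$, where $\mR=\{1<|x|<2\}$. We call $z\in\C$ an \emph{exponent} of $A$ if some non-zero $v\in\mH_z$ solves $\dv(A\nabla v)=0$ in $\R^n\setminus\{0\}$. Equivalently, the operator $L_A(z):\mH_0\to\mH_0'$ given by
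$$
  \langle L_A(z)V,W\rangle=\int_\mR A\nabla(|x|^zV)\cdot\nabla(|x|^{2-n-z}W)\,dx
$$
is not injective. This is an elliptic operator on the compact manifold obtained by identifying $x$ and $2x$. By G\aa rding's inequality it is Fredholm with index zero. It is polynomial in $z$, and the choice $W=\overline V$ shows that it is invertible at $z=1-n/2$. The exponents therefore form a discrete set. The transpose of $L_A(z)$ is $L_A(2-n-z)$, so
\begin{equation}\label{eq:dual}
  z\text{ is an exponent if and only if }2-n-z\text{ is an exponent.}
\end{equation}

A sequence of media $A_j$, with uniform bounds, is said to \emph{H-converge} to $A$ if the following holds on every open set and along every subsequence. If $v_j\to v$ weakly in $H^1$ and $\dv(A_j\nabla v_j)$ converges in $H^{-1}$, then $A_j\nabla v_j\to A\nabla v$ weakly in $L_2$. It suffices to check this on a family of open sets which covers almost all of $\R^n$. Convergence almost everywhere, with uniform bounds, implies H-convergence.

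\begin{prop}\label{prop:stable}
If $A_j$ H-converges to $A$, then every exponent $z_0$ of $A$ is a limit of exponents of $A_j$.
\end{prop}

\begin{proof}
Suppose that $z_j\to z$, that $V_j\to V$ weakly in $\mH_0$, and that $L_{A_j}(z_j)V_j\to g$ in norm. Then $L_A(z)V=g$, by H-convergence applied to $|x|^{z_j}V_j$.

Let $D$ be a small disc centered at $z_0$, with no exponent of $A$ on $\partial D$. For large $j$, the inverses $L_{A_j}(z)^{-1}$ exist and are uniformly bounded on $\partial D$. Otherwise we would find unit vectors $V_j$ as above, with $z_j\in\partial D$ and $g=0$. Then $V=0$, so $V_j\to0$ in $L_2(\mR)$, which contradicts G\aa rding's inequality.

If infinitely many $A_j$ had no exponent in $D$, the maximum principle would bound $L_{A_j}(z_0)^{-1}$ along this subsequence. For any $g$, a weak limit $V$ of $L_{A_j}(z_0)^{-1}g$ would solve $L_A(z_0)V=g$. So $L_A(z_0)$ would be surjective and hence injective, a contradiction.
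\end{proof}

Our main source of H-convergence is lamination. Fill an open set with periodic layers, with unit normal $e$, of two constant matrices $A$ and $C$ in proportions $1-f$ and $f$. As the period tends to $0$, the coefficients H-converge to
\begin{equation}\label{eq:lam}
  (1-f)A+fC-f(1-f)\frac{(C-A)e\otimes(C-A)e}{e\cdot(fA+(1-f)C)e}.
\end{equation}
See \cite{Ta} and \cite[Ch.~9]{Mi1}. The usual proof applies to complex matrices with positive definite real part. Indeed, by the div-curl lemma one may pass to weak limits in products of the indicator function of the layers with the normal flux and with the tangential derivatives, and in each phase these quantities determine all others linearly. For diagonal matrices and $e=e_j$, the formula \eqref{eq:lam} takes the harmonic mean of the $j$:th entries and the arithmetic mean of the other entries.

We laminate two isotropic materials,
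$$
  \text{the \emph{good} conductor } Te^{i\theta}I\qquad\text{and the \emph{poor} conductor }\delta e^{-i\theta}I.
$$
Their ratio is $\kappa=Me^{i\phi}$, where $M=T/\delta$. A \emph{laminate} is a matrix obtained from these by applying \eqref{eq:lam} finitely many times. We call a matrix \emph{attainable} if it is the limit, as $\delta\to0$ and $T\to\infty$ independently, of laminates in which the total proportion of the good conductor tends to $1$. The attainable matrices form a closed cone. It is invariant under rotations, and under \eqref{eq:lam} whenever the denominator is non-zero.

\begin{prop}\label{prop:lam}
In any dimension $d\ge2$, the matrix $e^{i\theta}S_++e^{-i\theta}S_-$ is attainable whenever $S_\pm$ are real, symmetric and positive semi-definite.
\end{prop}

\begin{proof}
Let $\omega=e^{\pm i\theta}$. There is a diagonal laminate $C=\delta'\omega(I+o(1))$ with $\delta'\to0$. For $\omega=e^{-i\theta}$, take the poor conductor. For $\omega=e^{i\theta}$, start with the poor conductor and insert the good one successively, with normals $e_1,\ldots,e_d$ and proportions $\sqrt\delta/T$. This gives $\delta'=(d-1)\sqrt\delta$.

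Given $s_1,\ldots,s_d>0$, we now start with the good conductor and insert $C$ successively, with normals $e_j$ and proportions $\delta'/s_j$. The $j$:th diagonal entry tends to infinity before step $j$, and equals $\omega s_j+o(1)$ from then on. By rotation and closure, $\omega S$ is attainable for every real $S\ge0$.

Finally, let $A$ be attainable and let $v$ be a real vector. Use \eqref{eq:lam} with $C=\omega(I+f^{-1}v\otimes v)$ and $e\perp v$, and let $f\to0$. This shows that $A+\omega\,v\otimes v$ is attainable. Starting from $A=0$, we obtain the proposition.
\end{proof}

\begin{ex}\label{ex:spiral}
Let $0<\alpha<(n-2)\sin^2(\phi/4)$. With $k=n/2-1$ and $s=k-\alpha$, the upper bound means that $s>k\cos\theta$. Put $\ell=-s\tan\theta$ and $x^\perp=(-x_2,x_1,0,\ldots,0)$. Consider the two spiral fields $w_\pm=(x\pm\ell x^\perp)/|x|$ and the medium
$$
  A=e^{i\theta}w_+\otimes w_++e^{-i\theta}w_-\otimes w_-+\tau\Big(I-\frac{x\otimes x}{|x|^2}\Big),\qquad\tau>0.
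$$
Its values are attainable, since $2\cos\theta=e^{i\theta}+e^{-i\theta}$. The function $u=|x|^{-\alpha-1}(x_1+ix_2)$ satisfies $x\cdot\nabla u=-\alpha u$ and $x^\perp\cdot\nabla u=iu$, and is a spherical harmonic of degree one on each sphere. Hence
\begin{align*}
  |x|^2\dv(A\nabla u)&=\Big(\sum_\pm e^{\pm i\theta}\big((s\pm i\ell)^2-k^2\big)-(n-1)\tau\Big)u\\
  &=\Big(2\cos\theta\Big(\frac{s^2}{\cos^2\theta}-k^2\Big)-(n-1)\tau\Big)u,
\end{align*}
where we used that $s\pm i\ell=se^{\mp i\theta}/\cos\theta$. The right hand side vanishes for a positive $\tau$, and then $-\alpha$ is an exponent of $A$.
\end{ex}

We now pass from media to domains. Fix a smooth bounded convex domain $D_0$ which coincides with $\{x_n<0\}$ near $0$. Let $\Psi$ be a smooth diffeomorphism of $\R^n\setminus\{0\}$ with $\Psi(2x)=2\Psi(x)$. The derivatives of $\Psi$ and $\Psi^{-1}$ are bounded, so $\Psi$ extends to a bi-Lipschitz map of $\R^n$. We call $\Omega=\Psi(D_0)$ a \emph{self-similar domain}. It is a bi-Lipschitz image of the ball, it is smooth except at $0$, and near $0$ it coincides with $\Omega_\infty=\Psi(\{x_n<0\})$.

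Let $\arg\kappa=\phi$ and $0<\alpha<n/2-1$. We say that a measurable set $\Gamma=2\Gamma$ has a \emph{singularity of order $\alpha$} for $\kappa$, if the medium $e^{-i\theta}(1+(\kappa-1)1_\Gamma)I$ has an exponent with real part $-\alpha$. We say the same of $\Omega$ if this holds for $\Gamma=\Omega_\infty$.

\begin{prop}\label{prop:domain}
Let $\alpha_0<(n-2)\sin^2(\phi/4)$. For every large $M$ there is a self-similar domain with a singularity of order $\alpha>\alpha_0$ for $\kappa=Me^{i\phi}$.
\end{prop}

\begin{proof}
Take $A$ from Example~\ref{ex:spiral} with $\alpha>\alpha_0$, and let $T=1/\delta=\sqrt M$. By Proposition~\ref{prop:lam} and the continuity of $A$, it is the uniform limit as $M\to\infty$ of media which equal a constant laminate on each of finitely many open pieces of $\mR$. By Proposition~\ref{prop:stable}, these have an exponent near $-\alpha$. Fix a large $M$. We undo the laminations one at a time, replacing \eqref{eq:lam} by fine layers on a piece of $\mR$ and extending by dilation. By Proposition~\ref{prop:stable}, each step moves the exponent as little as we like. After finitely many steps we have a set $\Gamma=2\Gamma$, filled with the good conductor, which has a singularity of order near $\alpha$.

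It remains to approximate $\Gamma$ in measure by sets $\Omega_\infty$, since then Proposition~\ref{prop:stable} applies once more. We work on the connected compact manifold obtained by identifying $x$ and $2x$. By the Lebesgue density and Vitali covering theorems, there are finitely many disjoint closed balls which nearly exhaust this manifold, and such that $\Gamma$ nearly coincides with the union of some of them. Call these balls marked.

There is a diffeomorphism, isotopic to the identity, which maps the marked balls into $\{x_n<0\}$ and the other balls into $\{x_n>0\}$. Indeed, the centers can be moved to any prescribed distinct points by an isotopy, and before doing so we can shrink each ball towards its center. Lifting the isotopy, we obtain a diffeomorphism of $\R^n\setminus\{0\}$ which commutes with $x\mapsto2x$. Its inverse is the required map $\Psi$.
\end{proof}

\begin{prop}\label{prop:eigen}
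Suppose that the self-similar domain $\Omega$ has a singularity of order $\alpha$ for $\kappa$. Then there is $\psi\ne0$, belonging to $L_p(\Sigma)$ whenever $q>(n-1)/\alpha$, such that $K^*\psi=\lambda\psi$. The potential $V=\mS\psi$ solves $\dv(a\nabla V)=0$ in $\R^n$. Near $0$ it satisfies $|\nabla V|\lesssim|x|^{\alpha+1-n}$ and $\nabla V\notin L_2$.
\end{prop}

\begin{proof}
By \eqref{eq:dual} there is a non-zero solution $v\in\mH_z$ for $\Omega_\infty$, with $\re z=\alpha+2-n$. The integral of $|\nabla v|^2$ over $2^{-j}\mR$ is a positive multiple of $2^{j(n-2-2\alpha)}$, so $\nabla v\notin L_2$ near $0$. Let $\eta$ be a cutoff which equals $1$ near $0$ and is supported where $\Omega=\Omega_\infty$. In $\R^n\setminus\{0\}$, the distribution $\dv(a\nabla(\eta v))$ has compact support and belongs to $H^{-1}$. By the Lax--Milgram lemma it equals $\dv(a\nabla w)$ for some $w\in\dot H^1$. Put $V=\eta v-w$.

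Away from $0$, the function $V$ solves a coercive transmission problem across a smooth interface, and so it is smooth up to $\Sigma$ from each side. See \cite[Thm.~4.20]{McL}. Rescaling these estimates to the annuli $2^{-j}\mR$ gives $|w|+|x||\nabla w|\lesssim|x|^{1-n/2}$ near $0$. Therefore
$$
  |V|+|x||\nabla V|\lesssim|x|^{\alpha+2-n}.
$$
The jump $\psi$ of the normal derivative of $V$ satisfies $|\psi|\lesssim|x|^{\alpha+1-n}$. It belongs to $L_p(\Sigma)$ if $p(n-1-\alpha)<n-1$, that is if $q>(n-1)/\alpha$.

The equations $\Delta V=\psi\,d\sigma$ and $\dv(a\nabla V)=0$ hold across $0$, since cutting off a test function at radius $r$ produces an error $O(r^\alpha)$. As $V$ vanishes at infinity, we have $V=\mS\psi$, and in particular $\psi\ne0$. Now \eqref{eq:trans} gives $K^*\psi=\lambda\psi$.
\end{proof}

We are now ready for our main results. Note that the level sets of $\arg\kappa$ are circular arcs in the $\lambda$-plane, which join $-1$ and $1$.

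\begin{thm}\label{thm:lens}
Let $n\ge3$ and $0<\phi<\pi$.
\begin{itemize}
\item[{\rm(i)}] If $q<q_n(\phi)$, then $K^*-\lambda$ is injective on $L_p(\Sigma)$, for every Lipschitz domain and every $\lambda\notin[-1,1]$ with $|\arg\kappa|\le\phi$.
\item[{\rm(ii)}] If $q>q_n(\phi)$ and $\kappa=Me^{i\phi}$ with $M$ large, then $\lambda$ is an eigenvalue of $K^*$ in $L_p(\Sigma)$ for some self-similar domain.
\end{itemize}
\end{thm}

\begin{proof}
In case (i), \eqref{eq:resolvent} and Corollary~\ref{cor:resolvent} show that the range of $\lambda-K$ on $L_q(\Sigma)$ contains all Lipschitz functions, and so is dense. For (ii), combine Proposition~\ref{prop:domain}, with $\alpha_0=(n-1)/q$, and Proposition~\ref{prop:eigen}.
\end{proof}

\begin{thm}\label{thm:main}
Let $n\ge3$ and $q_n=(4+2\sqrt2)(n-1)/(n-2)$.
\begin{itemize}
\item[{\rm(i)}] Let $\Omega$ be a Lipschitz domain and let $g$ be a Lipschitz function on $\Sigma$. If $q<q_n$, then $K^mg$ converges geometrically to a constant in $L_q(\Sigma)$. If $q\le q_n$, then $\|K^mg\|_q=O(R^m)$ for every $R>1$, and all eigenvalues of $K^*$ in $L_p(\Sigma)$ satisfy $|\lambda|\le1$.
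\item[{\rm(ii)}] If $q>q_n$, then there is a self-similar domain for which $K^*$ has an eigenvalue in $L_p(\Sigma)$ with $|\lambda|>1$. For all $g$ outside a closed hyperplane in $L_q(\Sigma)$, and in particular for some monomial, we have $\|K^mg\|_q\gtrsim|\lambda|^m$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Extend $g$ to a compactly supported Lipschitz function. On the circle $|\lambda|=R>1$ we have $\max|\arg\kappa|<\pi/2$, so $u_\lambda$ is bounded in $L_{q_n}(\Sigma)$ there by Corollary~\ref{cor:resolvent}. By \eqref{eq:intertwine},
$$
  K^mg=\frac1{2\pi i}\int_{|\lambda|=R}\lambda^mu_\lambda|_\Sigma\,d\lambda,
$$
and hence $\|K^mg\|_{q_n}=O(R^m)$. For $2\le q<q_n$, H\"older's inequality and Proposition~\ref{prop:poincare} give $\|K^mg-c\|_q=O((\rho^tR^{1-t})^m)$, where $t>0$ depends only on $q$ and $n$. We choose $R$ close to $1$. Finally, if $K^*\psi=\lambda\psi$ with $\psi\neq 0$, then
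\begin{equation}\label{eq:pair}
  \langle\psi,K^mg\rangle=\lambda^m\langle\psi,g\rangle.
\end{equation}
Choosing $g$ with $\langle\psi,g\rangle\ne0$ shows that $|\lambda|\le1$.

(ii) Choose $\phi<\pi/2$ with $q>q_n(\phi)$, and apply Theorem~\ref{thm:lens}(ii) and \eqref{eq:pair}. Since polynomials are dense in $L_q(\Sigma)$, some monomial is not annihilated by $\psi$.
\end{proof}

\section{Maxwell scattering in lossy media}\label{sec:maxwell}

In this section $n=3$, and we consider Maxwell's equations
\begin{equation}\label{eq:maxwell}
  \curl E=ik\mu H,\qquad\curl H=-ikaE,
\end{equation}
with wave number $k>0$, relative permeability $\mu$ and relative complex permittivity $a$. The argument of $a$ is the loss angle.

\begin{prop}\label{prop:edge}
Let $a$ and $\mu$ be bounded measurable functions with $|a|\approx1$ and $0\le\arg a\le\phi$. If $E,H\in L_2$ solve \eqref{eq:maxwell} near $x_0$, then \eqref{eq:edge} holds for every $\gamma<\cos(\phi/2)$.
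\end{prop}

\begin{proof}
Let $\eta$ be a cutoff which equals $1$ near $x_0$. Since $\curl(\eta E)\in L_2$, the Helmholtz decomposition $\eta E=\nabla u+W$ has $W\in H^1\subset L_6$. Near $x_0$ we have $\dv(a\nabla u)=-\dv(aW)$. Proposition~\ref{prop:moser} shows that $u\in L_{3s}$ near $x_0$, for $s<\sin^{-2}(\phi/4)$. On balls centered at $x_0$, the inequalities of Caccioppoli and H\"older give
$$
  \int_{B_r}|E|^2\lesssim r^{-2}\int_{B_{2r}}|u|^2+\int_{B_{2r}}|W|^2\lesssim r^{1-2/s}+r^2.
$$
It remains to note that $1-2\sin^2(\phi/4)=\cos(\phi/2)$.
\end{proof}

For the converse, let $\mu=1$ and $a=1+(\kappa-1)1_\Omega$ with $\arg\kappa=\phi$. For every compactly supported $J\in L_2$, the equation
\begin{equation}\label{eq:curlcurl}
  \curl\curl E-k^2aE=J
\end{equation}
has a unique outgoing solution with $E,\curl E\in L_{2,\rm loc}$. Indeed, the corresponding volume integral operator on $L_2(\Omega)$ is a compact perturbation of the invertible operator $I+(\kappa-1)1_\Omega\nabla\Delta^{-1}\dv$. It is injective, since the imaginary part of the energy identity forces $E=0$ in $\Omega$ when $J=0$ and $\im\kappa>0$. In particular, each incident plane wave $E^0=be^{ikd\cdot x}$, with $|d|=1$ and $b\cdot d=0$, determines a total field $E$ of locally finite energy. For far field patterns and Rellich's lemma we refer to \cite[Ch.~6]{CK}.

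\begin{prop}\label{prop:planewave}
Suppose that the self-similar domain $\Omega\subset\R^3$ has a singularity of order $\alpha$ for $\kappa$, and let $k>0$. For almost every plane wave, the total field violates \eqref{eq:edge} at $x_0=0$ for all $\gamma>1-2\alpha$.
\end{prop}

\begin{proof}
We first construct an outgoing solution $E^*$ of infinite energy, without sources. Take $V=\mS\psi$ from Proposition~\ref{prop:eigen}. Since $K1=1$ and $\lambda\ne1$, we have $\langle\psi,1\rangle=0$, and so $\nabla V=O(|x|^{-3})$ at infinity. Thus $a\nabla V$ is a divergence free field in $L_{6/5}(\R^3)$. Then $Z=-k^2\Phi*(a\nabla V)\in\dot H^1$ is divergence free, and $\curl\curl Z=k^2a\nabla V$.

Let $\eta$ be a radial cutoff which equals $1$ on a ball containing $\overline\Omega$. The field $\eta(\nabla V+Z)$ solves \eqref{eq:curlcurl} with a compactly supported $J\in L_2$, which equals $-k^2aZ$ on this ball. Subtracting the outgoing finite energy solution, we obtain an outgoing distribution solution $E^*$ of \eqref{eq:curlcurl} with $J=0$. It satisfies
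$$
  E^*\notin L_{2,\rm loc},\qquad\curl E^*\in L_{2,\rm loc},\qquad|x|^{\gamma/2}E^*\in L_{2,\rm loc}\quad\text{for }\gamma>1-2\alpha.
$$
Its far field pattern $E^*_\infty$ is not identically zero. Otherwise Rellich's lemma would give $E^*=0$ in $\Omega^-$. Then $E^*$ would be a compactly supported solution of the constant coefficient equation $\curl\curl E^*=k^2\kappa E^*$ in $\R^3$, and the Fourier transform would show that $E^*=0$.

Suppose now that a total field $E$ satisfies \eqref{eq:edge} for some exponent greater than $1-2\alpha$. Then $|x|^{-\gamma/2}E\in L_{2,\rm loc}$ for some $1-2\alpha<\gamma<1$. Mollification converges in $L_2$ with the $A_2$ weights $|x|^{\pm\gamma}$, and it commutes with $\curl$. We may therefore test the equation for $E$ with $\eta E^*$, and the equation for $E^*$ with $\eta E$. The difference of the two identities is
$$
  \int\nabla\eta\cdot(E^*\times\curl E-E\times\curl E^*)\,dx=0.
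$$
The field in parentheses is divergence free in $\Omega^-$, so its flux through large spheres vanishes. The outgoing part $E-E^0$ contributes nothing to this flux, by the radiation condition. By the integral formula for far field patterns, the contribution of $E^0$ is a non-zero constant times $b\cdot E^*_\infty(-d)$. Thus $b\cdot E^*_\infty(-d)=0$. Since $E^*_\infty$ is a non-zero real analytic tangential field on the sphere, this holds only for a null set of pairs $(b,d)$.
\end{proof}

\begin{thm}\label{thm:maxwell}
Let $0<\phi<\pi$. The edge condition \eqref{eq:edge} holds for all $\gamma<\cos(\phi/2)$, in all media as in Proposition~\ref{prop:edge}. Conversely, in each of the following cases there is a homogeneous non-magnetic body $\Omega$ with loss angle $\phi$, smooth except at one point, such that \eqref{eq:edge} fails for every $k>0$ and almost every incident plane wave.
\begin{itemize}
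\item[{\rm(i)}] For any given $\gamma>\cos(\phi/2)$, with $\Omega$ Lipschitz.
\item[{\rm(ii)}] For some $\gamma<1$, with $\Omega$ strongly Lipschitz.
\end{itemize}
\end{thm}

\begin{proof}
The first statement is Proposition~\ref{prop:edge}. For (i), combine Propositions~\ref{prop:domain} and \ref{prop:planewave}. For (ii), use Theorem~\ref{thm:graph} below in place of Proposition~\ref{prop:domain}.
\end{proof}

\begin{ex}
Take $\phi<\pi/2$ in Theorem~\ref{thm:maxwell}(ii). The body then has positive permittivity and conductivity, and falls within the setting of \cite[Sec.~5]{Ro} with one bounded material. Algorithm 5.1 there represents the fields on each side of $\Sigma$ as Cauchy integrals $F$ of densities $h\in L_2(\Sigma)$, with kernels which are locally $O(|x-y|^{-2})$. For small $\varepsilon>0$, the Cauchy--Schwarz inequality gives
$$
  |F(x)|^2\lesssim\int_\Sigma|x-y|^{-2-\varepsilon}|h(y)|^2d\sigma(y),
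$$
and so $\int_{B_r}|F|^2\lesssim r^{1-\varepsilon}$. For almost every plane wave, the physical field therefore has no such representation. Thus the well posedness conjecture for that algorithm fails, at every frequency and for arbitrarily small loss angles. No other choice of ansatz with $L_2$ densities in the Cauchy integrals can repair it.
\end{ex}

\section{Problems on strongly Lipschitz domains}\label{sec:graph}

It remains to construct singularities on Lipschitz graphs. We write $x=(x',y)$ with $x'\in\R^{n-1}$.

\begin{prop}\label{prop:subgraph}
Let $\varphi_0:\R^{n-1}\to[-\infty,\infty]$ be measurable with $\varphi_0(2x')=2\varphi_0(x')$. If $\{y<\varphi_0(x')\}$ has a singularity of order $\alpha$ for $\kappa$, then there are strongly Lipschitz self-similar domains with singularities for $\kappa$ of orders arbitrarily close to $\alpha$.
\end{prop}

\begin{proof}
We approximate $\varphi_0$ almost everywhere by functions $\varphi$ which are smooth away from $0$ and satisfy $\varphi(2x')=2\varphi(x')$. These are Lipschitz. Their subgraphs are of the form $\Omega_\infty$, with
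$$
  \Psi(x',y)=\Big(x',\,y+\varphi(x')\chi\big(\tfrac y{C|x'|}\big)\Big),
$$
where $\chi\in C_c^\infty(\R)$, $\chi(0)=1$ and $C$ is large. Now apply Proposition~\ref{prop:stable}.
\end{proof}

For $n\ge4$, we will simply apply this to a vertical cylinder. For $n=3$ we need nested families of planar laminates. A \emph{chain} is a finite sequence $(B_k)$ of symmetric $2\times2$ matrices, whose entries we denote by
$$
  B_k=\begin{bmatrix}b_k&g_k\\g_k&c_k\end{bmatrix}.
$$
We laminate chains termwise, with the same normal and proportion for all $k$. An \emph{elementary} chain equals the good conductor for $k<k_0$ and the poor conductor for $k\ge k_0$, where we include the two constant chains. A chain is \emph{attainable} if it is the limit, as $\delta\to0$ and $T\to\infty$, of laminates of elementary chains in which the proportion of the constant good chain tends to $1$. These again form a closed cone, which is invariant under \eqref{eq:lam} when no denominator vanishes. We claim that
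\begin{equation}\label{eq:add}
  \text{if }(B_k)\text{ is attainable, then so is }(B_k+1_{k<k_0}\,\omega\,v\otimes v),
\end{equation}
for $\omega=e^{\pm i\theta}$, any real vector $v$ and any $k_0\le\infty$.

For $k_0=\infty$, this follows from the proof of Proposition~\ref{prop:lam}. In general, insert into the constant good chain the elementary chain which changes at $k_0$, with normals $e_1,e_2$ and proportions $\sqrt\delta$. The result equals the good conductor for $k<k_0$, and is $O(\sqrt\delta)$ for $k\ge k_0$. Using it as the starting material in the second step of that proof, we see that $(1_{k<k_0}\omega S)$ is attainable for every real $S\ge0$. Adding constants, we see that so is $(\omega(I+1_{k<k_0}f^{-1}v\otimes v))$. The last step of that proof now gives \eqref{eq:add}.

We generate attainable chains from two-terminal electrical networks. Each branch $l$ has an admittance $\sigma_l$, which is a positive multiple of $e^{i\theta}$ or $e^{-i\theta}$, and is either fixed or a switch. By a \emph{network} we mean one which is built by the following rules. A single switch is a network. If $\mN_1$ and $\mN_2$ are networks, then so is the result of connecting a fixed branch in parallel with $\mN_2$, and $\mN_1$ in series with this. The fixed branches then connect every inner node to a terminal, but do not connect the two terminals.

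Number the switches $1,\ldots,N$ and give each of them a real number $\gamma_l$. Let $\gamma_l=0$ on the fixed branches. For $0\le k\le N$, we remove the first $k$ switches and define $\xi\cdot B_k\xi$ to be the stationary value of
\begin{equation}\label{eq:network}
  \sum_l\sigma_l(U_l+\gamma_l\xi_1)^2
\end{equation}
with respect to the potentials at the inner nodes. Here $U_l$ is the potential drop along branch $l$, and the drop between the terminals is $\xi_2$. The stationary point is unique, since $\re\sigma_l>0$. For real $\xi$, the stationary value equals $\sum\sigma_l|U_l+\gamma_l\xi_1|^2$, and so it lies in the sector $|\arg|\le\theta$. Note that $B_N=0$.

\begin{prop}\label{prop:network}
The chain $(B_k)_{k=0}^N$ of a network is attainable.
\end{prop}

\begin{proof}
We use induction over the rules, allowing all values of the numbers $\gamma_l$ and all times of removal. A single switch, and the addition of a parallel fixed branch, are covered by \eqref{eq:add}. Write $A[\xi]=\xi\cdot A\xi$. The series connection of $A$ and $C$ is the stationary value in $U$ of $A[\xi_1,U]+C[\xi_1,\xi_2-U]$. The laminate \eqref{eq:lam}, with $e=e_2$ and $f=1/2$, is the stationary value in $U$ of $\frac12A[\xi_1,\xi_2+U]+\frac12C[\xi_1,\xi_2-U]$. So the series connection equals half the laminate of the two parts, taken with all $\gamma_l$ doubled. The denominator in \eqref{eq:lam} is non-zero, thanks to the fixed branch.
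\end{proof}

The entry $c_{k-1}$ does not depend on $\gamma$, whereas $g_{k-1}$ is a linear form and $b_{k-1}$ is a quadratic form in $\gamma_k,\ldots,\gamma_N$. Let $I_k$ be the coefficient of $\gamma_k$ in $g_{k-1}$, and let $Y_k$ be the coefficient of $\gamma_k^2$ in $b_{k-1}$. Then $|\arg Y_k|\le\theta$. Moreover $Y_k\ne0$, since if $\xi_2=0$ and the drops along all fixed branches vanish, then $U_k=0$.

\begin{prop}\label{prop:koch}
There are networks for which $c_0$ is arbitrarily close to $e^{i\theta}$ and $Q=\sum_k|I_k|^2/|Y_k|$ is arbitrarily large.
\end{prop}

\begin{proof}
Consider the network just before switch $k$ is removed, with $\xi_1=0$ and $\xi_2=1$. If an extra drop $s$ is added in this branch, then the stationary value of \eqref{eq:network} is $c_{k-1}+2I_ks+Y_ks^2$. Removing the switch amounts to making this stationary in $s$. Hence $c_{k-1}-c_k=I_k^2/Y_k$, and $Q$ is the length of the polygon with vertices $c_0,\ldots,c_N$. Connecting an admittance $\sigma$ in series with the switch amounts to first adding $\sigma s^2$, and gives the value
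$$
  c'_k=c_{k-1}-\frac{I_k^2}{Y_k+\sigma}.
$$
We choose $\sigma=|Y_k|e^{\pm i\theta}$, with a sign for which the angle between $\sigma$ and $Y_k$ is at least $\theta$. Then
$$
  |c_{k-1}-c_k'|+|c_k'-c_k|=\frac{|Y_k|+|\sigma|}{|Y_k+\sigma|}\,|c_{k-1}-c_k|\ge\frac{|c_{k-1}-c_k|}{\cos(\theta/2)}.
$$

We now refine the network. In series with each switch $k$ we connect this fixed branch, bridged by a new switch which is removed just before switch $k$. The result is again a network. As the admittances of the new switches tend to infinity, its polygon converges to $c_0,c_1',c_1,c_2',\ldots,c_N$. Thus we can multiply $Q$ by at least a fixed factor greater than $1$, while changing $c_0$ as little as we like. Start from a single switch with admittance $e^{i\theta}$, and iterate.
\end{proof}

Next we stack the terms of a chain between cones. Let $(r,\vartheta,y)$ be cylindrical coordinates in $\R^3$, and put $t=y/r$ and $h=e^{i\theta}$. Given a chain $(B_k)_{k=-1}^N$ and numbers $0=t_0<\dots<t_N$, we let $B(t)=B_k$ for $t_k<t<t_{k+1}$, where $t_{-1}=-\infty$ and $t_{N+1}=\infty$. The \emph{conical medium} of the chain is the medium with matrix $\diag(B(t),h)$ in the frame $(e_r,e_\vartheta,e_y)$.

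\begin{prop}\label{prop:cone}
Some attainable chain has a conical medium with an exponent $z$ such that $-1/2<\re z<0$.
\end{prop}

\begin{proof}
Take a network from Proposition~\ref{prop:koch} with $Q$ large. Let $\omega$ be either $1$ or $e^{i\theta}$, and put $\varpi=\sqrt{\omega h}$. The two possible values of $\varpi$ are linearly independent over $\R$. So for one of them, the real numbers
$$
  \beta_k=-Q^{-3/4}\,\frac{\im(I_k/\varpi)}{|Y_k|}
$$
satisfy
\begin{equation}\label{eq:beta}
  \sum_k\beta_k\im(I_k/\varpi)\le-C_\theta Q^{1/4},\qquad\sum_k|I_k\beta_k|\le Q^{1/4},\qquad\sum_k|Y_k|\beta_k^2\le Q^{-1/2},
\end{equation}
where $C_\theta>0$ depends only on $\theta$. For $1\le k\le N$, let $t_k=\Lambda^k$ and $\gamma_k=\beta_k/t_k$. We extend the chain of the network by $B_{-1}=B_0+\omega e_1\otimes e_1$, and then add $\varepsilon hI$ to every term. Denote the entries of the resulting function $B(t)$ by $b,g,c$. The chain that we use is
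$$
  \begin{bmatrix}b&\tau g\\\tau g&\tau^2c\end{bmatrix},\qquad \tau>0.
$$
Its terms have positive definite real parts. It is attainable by \eqref{eq:add} and Proposition~\ref{prop:network}, applied with $\tau^2\sigma_l$ and $\gamma_l/\tau$. We will let first $\tau\to0$, then $\varepsilon\to0$, and then $\Lambda\to\infty$.

We look for a solution $u=r^ze^{i\vartheta}U(t)$ with $z=\tau\zeta$, where $\zeta$ stays in a fixed large disc. Put
$$
  X=b(zU-tU')+i\tau gU,\qquad J=hU'-tX.
$$
The flux of $u$ across the cone $y=tr$ is proportional to $J$. So, away from the axis, $u$ is a weak solution if $U$ and $J$ are continuous and
\begin{equation}\label{eq:ode}
  J'+(z+1)X+i\tau g(zU-tU')-\tau^2cU=0.
\end{equation}
With $J=\tau j$, this is a linear first order system for $(U,j)$. Its coefficients are holomorphic in $\zeta$ and $\tau$, and bounded on $[0,t_N]$. At $\tau=0$ it reads
$$
  U'=0,\qquad j'=\frac{btj-h(b\zeta+ig)U}{h+bt^2}.
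$$
If $U=1$ and $R=\sqrt{1+bt^2/h}$, the last equation says that
\begin{equation}\label{eq:invariant}
  \frac{j+(b\zeta+ig)t}R\quad\text{is constant in each layer.}
\end{equation}

In the two unbounded layers we solve \eqref{eq:ode} exactly. In a layer, the equation for $u$ is
$$
  r^{-2}b\big((r\partial_r+i\tau g/b)^2-\mu^2\big)u+h\partial_y^2u=0,\qquad\mu=\tau\sqrt{(bc-g^2)/b^2}.
$$
Multiplying $u$ by $r^{i\tau g/b}$ and rescaling $y$ by $\sqrt{b/h}$ turns this into Laplace's equation with angular index $\mu$. With $w=z+i\tau g/b$ and $s=\sqrt{b/h}\,t/R$, we therefore have the solutions $U=R^wP(\pm s)$, where
$$
  P(s)=\Big(\frac{1+s}{1-s}\Big)^{\mu/2}{}_2F_1\Big(-w,w+1;1+\mu;\frac{1+s}2\Big)
$$
is an associated Legendre function. We take the upper sign for $t<0$ and the lower sign for $t>t_N$. In the first of these layers $(b,g,c)$ is close to $(\omega,0,e^{i\theta})$, and in the second it equals $(\varepsilon h,0,\varepsilon h)$. In both we have $\re(b/h)>0$, so that $|s|<1$. Near the axis, $|u|+r|\nabla u|=O(r^{\re(\mu-i\tau g/b)})$, with a positive power of $r$. Thus $u$ is an $H^1$ solution across the axis, away from the origin.

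The hypergeometric series equals $1+w\log\frac{1-s}2+O(\tau^2)$, locally uniformly for $|s|<1$. It follows that
$$
  \frac JU=\pm\sqrt{bh}\,R\,(1-s^2)\frac{P'(\pm s)}{P(\pm s)}=\pm\sqrt{bh}\,R\,\big(\mu-(1\pm s)w+O(\tau^2)\big).
$$
Normalize the solution in the lowest layer by $U(0)=1$, and continue it to $t_N$ using \eqref{eq:ode}. Let $j_+$ be the value of $j/U$ at $t_N$ for the solution in the top layer. Each zero of the holomorphic function
$$
  F(\zeta)=j(t_N)-j_+U(t_N)
$$
gives an exponent $z=\tau\zeta$.

We now take the three limits, all of which are locally uniform in $\zeta$. After the first, we have $U=1$ and $j_+=O(\sqrt\varepsilon)$, so $j_+$ disappears in the second. In the third, $b_0$ and $g_0$ tend to $0$, and therefore $j(0)$ tends to
$$
  j_0=\varpi\big(\sqrt{c_0/\omega}-\zeta\big).
$$
In the layer $t_{k-1}<t<t_k$, the triple $(bt,gt,bt^2)$ tends to $(0,0,0)$ at the lower end and to $(0,I_k\beta_k,Y_k\beta_k^2)$ at the upper end. By \eqref{eq:invariant}, the limits $j_k$ of $j(t_k)$ satisfy
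$$
  j_k=R_kj_{k-1}-iI_k\beta_k,\qquad R_k=\sqrt{1+Y_k\beta_k^2/h}.
$$
Thus $F$ converges to the non-constant affine function $j_N$, whose zero is
$$
  \zeta_0=\sqrt{c_0/\omega}-i\sum_{k=1}^N\frac{I_k\beta_k}{\varpi R_1\cdots R_k}.
$$
By \eqref{eq:beta}, we have $R_1\cdots R_k=1+O(Q^{-1/2})$ and
$$
  \re\zeta_0\le2-C_\theta Q^{1/4}+O(Q^{-1/4}).
$$
This is negative when $Q$ is large. By Rouch\'e's theorem, $F$ has a zero with negative real part if we choose in turn $\Lambda$ large, $\varepsilon$ small and $\tau$ small. For small $\tau$ we also have $|z|<1/2$.
\end{proof}

\begin{thm}\label{thm:graph}
Let $n\ge3$ and $0<\phi<\pi$. For every large $M$, there is a strongly Lipschitz self-similar domain in $\R^n$ with a singularity of some order $\alpha>0$ for $\kappa=Me^{i\phi}$. If $n\ge4$, we can have $\alpha$ exceed any given number below $(n-3)\sin^2(\phi/4)$.

Consequently, the conclusion of Theorem~\ref{thm:main}{\rm(ii)} holds with a strongly Lipschitz domain for some $q<\infty$ if $n=3$, and for every $q>(4+2\sqrt2)\frac{n-1}{n-3}$ if $n\ge4$. Neumann's series converges in $L_q$ for all smooth data, on all strongly Lipschitz domains in all dimensions $n\ge3$, if and only if $q\le4+2\sqrt2$.
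\end{thm}

\begin{proof}
Let $n\ge4$. Proposition~\ref{prop:domain} gives a set $\Gamma\subset\R^{n-1}$ with a singularity of the required order $\alpha<(n-3)/2$. The corresponding solution $v$ belongs to $H^1_{\rm loc}(\R^{n-1})$. It solves the equation across $0$, since points have zero capacity. Hence $v(x')$ shows that $\Gamma\times\R$ has a singularity of order $\alpha$. This set is the subgraph of a function with values $\pm\infty$, so Proposition~\ref{prop:subgraph} applies.

Let $n=3$ and $T=1/\delta=\sqrt M$. Approximate the chain from Proposition~\ref{prop:cone} by laminates $(B_k^M)$ of elementary chains. The same laminations in $\R^3$, with horizontal normals, give $\diag(B_k^M,h_k^M)$, where $h_k^M$ is the arithmetic mean of the conductivities. The proportion of the good conductor tends to $1$, so $h_k^M/T\to e^{i\theta}$. We place these matrices, in the frame $(e_r,e_\vartheta,e_y)$, between the cones $y=\sqrt T\,t_kr$. Rescaling $y$ by $\sqrt T$ does not change the exponents, and turns these media into media which converge uniformly to the conical one. By Proposition~\ref{prop:stable}, they have an exponent with $-1/2<\re z<0$ when $M$ is large.

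Fix such an $M$. We approximate the frame by one which is constant on each of finitely many sectors. We then undo the laminations as in Proposition~\ref{prop:domain}, working over the planar annulus $1<r<2$ and using the same vertical layers for all $y$. By Proposition~\ref{prop:stable}, the exponent persists. In the end almost every vertical line carries an elementary chain, so the good conductor fills a subgraph. Proposition~\ref{prop:subgraph} applies again.

For the remaining statements we take $\phi$ slightly less than $\pi/2$, and use Proposition~\ref{prop:eigen}, \eqref{eq:pair} and Theorem~\ref{thm:main}(i).
\end{proof}

\end{document}
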